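\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}

\def\R{\mathbb R}
\def\proof{\noindent{\bf Proof }}
\def\proofbox{\hfill\mbox{\bf Q.E.D.}\medskip}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{The Kepler bound for finite packings of equal balls, and the critical parameter of the ball in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

MSC2020 Subject class: 52C17

\begin{abstract}
Let $\varrho_0=(2\sqrt2/\pi)^{1/2}=0.9488\ldots$. We prove that among all packings of $n$ unit balls in $\R^3$, the sausage minimizes the volume of the $\varrho_0$-neighbourhood of the convex hull of the centres. Hence the sausage parameter and the critical parameter of the three-dimensional ball coincide, as conjectured by Betke, Henk and Wills. It also follows that every packing of at least four equal balls in a convex body has density less than $\pi/\sqrt{18}$.
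\end{abstract}

\section{Introduction}

Packings of equal balls have a finite and an infinite theory (see K. B\"or\"oczky, Jr. \cite{Bor04} and M. Henk, J.M. Wills \cite{HeW}). In the plane, the two are joined by a single sharp inequality. In three-space, T.C. Hales \cite{Hal12,Hal17} proved that infinite packings have density at most $\pi/\sqrt{18}$, but for a finite packing his bound has an error term coming from the boundary. Our aim is to find the sharp finite form.

We call $C\subset\R^d$ a packing set if its points are at distance at least $2$ from each other, and a sausage if it consists of collinear points with consecutive ones at distance $2$. We write $[C]$ for the convex hull, $B^d$ for the unit ball, and $V(\cdot)$ for the volume.\\

\noindent{\bf Theorem A }{\it For $0<\varrho\leq\sqrt3/2$, the sausage minimizes $V([C]+\varrho B^2)$ among the $n$-point packing sets $C\subset\R^2$. For $\varrho\geq\sqrt3/2$, all these sets satisfy $V([C]+\varrho B^2)\geq\sqrt{12}\,(n-1)+\pi\varrho^2$.}\\

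Theorem A goes back to H. Groemer \cite{Gro60} and N. Oler \cite{Ole61}. Its parametric form is due to U. Betke, M. Henk, J.M. Wills \cite{BHW94}, who defined
$$
\delta_\varrho(B^d,n)=\max_{\#C=n}\frac{n\,V(B^d)}{V([C]+\varrho B^d)}
\mbox{ \ \ and \ \ }
\delta_\varrho(B^d)=\limsup_{n\to\infty}\delta_\varrho(B^d,n).
$$
The {\it sausage parameter} $\varrho_s(B^d)$ is the supremum of those $\varrho$ for which $\delta_\varrho(B^d)$ is the limit density of sausages. The {\it critical parameter} $\varrho_c(B^d)$ is the infimum of those $\varrho$ for which $\delta_\varrho(B^d)$ is the density $\delta(B^d)$ of the densest infinite packing. It is proved in \cite{BHW94} that $\varrho_s(B^d)\leq\varrho_c(B^d)\leq2$. The equality $\varrho_s(B^d)=\varrho_c(B^d)$ is conjectured as part of the Strong Sausage Conjecture (see \cite[Section~3]{HeW}). To our knowledge, it has been established in the literature only for $d=2$, and it was not known whether $\varrho_c(B^3)\leq1$.

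The related sausage conjecture of L. Fejes T\'oth \cite{FTL75} says that sausages are optimal for $\varrho=1$ and $d\geq5$. U. Betke, M. Henk \cite{BeH98} verified it for $d\geq42$, and it has just been proved for all $d\geq5$ (see \cite{Sau26}, and \cite{MW}, where the result is credited to Stolzenberg). For $d\geq5$, the value $\varrho=1$ lies strictly below the point where sausages and infinite packings are equally dense. We work exactly at that point, so our inequality contains the Kepler conjecture. Set
$$
\varrho_0=\left(\frac{2\sqrt2}{\pi}\right)^{1/2}=0.9488\ldots
\mbox{ \ \ and \ \ }\kappa=\frac{4\pi}3 .
$$

\begin{theo}
\label{main}
If $C\subset\R^3$ is a packing set of $n\geq 1$ points, then
$$
V([C]+\varrho B^3)\geq\left\{
\begin{array}{ll}
2\pi\varrho^2(n-1)+\kappa\varrho^3&\mbox{for }0<\varrho\leq\varrho_0,\\[0.5ex]
4\sqrt2\,(n-1)+\kappa\varrho^3&\mbox{for }\varrho\geq\varrho_0.
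\end{array}\right.
$$
Sausages attain equality for $\varrho\leq\varrho_0$, and only they do for $\varrho<\varrho_0$.
\end{theo}

\begin{coro}
\label{parameters}
We have $\varrho_s(B^3)=\varrho_c(B^3)=\varrho_0$, and
$\delta_\varrho(B^3)=\max\{\frac2{3\varrho^2},\frac{\pi}{\sqrt{18}}\}$ for every $\varrho>0$.
\end{coro}

L. Fejes T\'oth \cite{FTL49} showed that two or more equal discs packed in a convex domain have density less than $\pi/\sqrt{12}$. We obtain the spatial counterpart.

\begin{coro}
\label{container}
Any packing of at least four equal balls in a convex body in $\R^3$ has density less than $\pi/\sqrt{18}$.
\end{coro}

The constant is best possible, and three balls in a row have density $\frac34>\frac\pi{\sqrt{18}}$ in their convex hull.

The Strong Sausage Conjecture as stated in \cite{HeW} also asserts, for each individual $n$ and $\varrho$, that either the sausage is optimal or $\delta_\varrho(B^d,n)<\delta(B^d)$. In the plane this fails for seven discs and $\varrho$ slightly above $\sqrt3/2$. For $d=3$ and $n\geq2$, we prove it outside the interval $\varrho_0<\varrho<\varrho_0+0.14\,(n-1)^{-2/3}$. We do not decide it inside this interval, where Theorem~\ref{main} gives the same kind of bound as Theorem~A.

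As for notation, $o$ is the origin, $\sigma$ is the invariant probability measure on $S^2$, and distances on $S^2$ are angles. Solid and dihedral angles of cells are normalized so that the full angle is $1$.

Our method resembles, and shares its orthoscheme tools with, the stability proof for the simplex bound by K. B\"or\"oczky, K.J. B\"or\"oczky, A. Glazyrin, \'A. Kov\'acs \cite{BBGK}, which builds on \cite{Rog58} and \cite{Bor78}. They sort the orthoschemes of the Dirichlet--Voronoi cells by diameter. The short ones lose only a controlled amount, the long ones gain, and a large hole forces enough long ones. For a centre near the boundary of $[C]$, the outside of $[C]$ is such a hole, and we measure the gain by the isoperimetric inequality on $S^2$. For the other centres we rely on the inequalities of Hales. These are computer assisted, while our own estimates can be checked with a pocket calculator. Dirichlet--Voronoi cells were applied to sausages in \cite{BHW94,BeH98}, and the volume of one ball is shared out among the cells also in the proof of the sausage conjecture (see \cite{MW}).

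Section~\ref{secprep} contains two auxiliary lemmas. Section~\ref{secmarchal} recalls the inequalities of Hales and transfers them to finite packings. Section~\ref{seclocal} formulates a local inequality, and Section~\ref{secest} provides the estimates needed for it. The local inequality is proved in Sections~\ref{secdeep} and \ref{secbd}, and Section~\ref{secend} derives the results above.

\section{Two auxiliary statements}
\label{secprep}

A subset of a packing set is called {\it small} if it has at least two points and lies on a sphere of radius less than $\sqrt2$. The following fact is standard (compare \cite{Ran55}, \cite{Bor78} and \cite[Section~6]{BBGK}).

\begin{lemma}
\label{small}
A small subset $S$ of a packing set $Z$ is affinely independent. Its circumcentre $c$ lies in the relative interior of $[S]$, and the points of $Z\setminus S$ are farther from $c$ than the points of $S$.
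\end{lemma}
\proof If $z$ is the centre of a sphere of radius less than $\sqrt2$ through $S$, then the vectors $x-z$, $x\in S$, have pairwise negative scalar products. In a non-trivial linear relation among such vectors, the coefficients cannot have both signs, because the two sides of the resulting equation would have negative scalar product. No coefficient can vanish either, as one sees by multiplying the relation by the corresponding vector. Thus $S$ is affinely independent, and the choice $z=c$ shows that all barycentric coordinates of $c$ are positive.

Let $\eta<\sqrt2$ be the circumradius, and let $\|y-c\|\leq\eta$. Some $x\in S$ satisfies $\langle x-c,y-c\rangle\geq0$, hence $\|x-y\|^2\leq2\eta^2<4$. So $y\notin Z\setminus S$.
\proofbox

Throughout the paper, we use the constants
$$
\lambda=4\sqrt2=2\pi\varrho_0^2,\qquad k=\tfrac23\varrho_0=0.632566\ldots,\qquad a=\lambda\,\frac{1/\sqrt2-k}{1-1/\sqrt2}=1.439\ldots,
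$$
and note that $\kappa\varrho_0^3=k\lambda$. For $\theta\in[0,\frac\pi2]$, let $s(\theta)=\frac12(1-\cos\theta)$ be the measure of a cap of radius $\theta$, and let
$$
w(\theta)=\frac{\kappa\varrho_0^3}{\sin^3\max\{\theta,\frac\pi4\}}-\lambda,\qquad
J(\theta)=\left\{
\begin{array}{ll}
a\,s(\theta)&\mbox{if }\theta\leq\frac\pi4,\\[0.5ex]
\frac\lambda2(\cos\theta-k\cot\theta)&\mbox{if }\theta\geq\frac\pi4.
\end{array}\right.
$$
The function $w$ is non-increasing, and $w(0)=4.46\ldots>a$. The function $J$ is continuous and non-negative, $J(\frac\pi2)=0$, and differentiation gives
\begin{equation}
\label{Jw}
J(\theta)=J({\textstyle\frac\pi4})+\int_{\pi/4}^\theta w\,ds\mbox{ \ \ for }{\textstyle\frac\pi4\leq\theta\leq\frac\pi2}.
\end{equation}
For a finite $E\subset S^2$, we set $E(\theta)=\{u\in S^2:\dist(u,E)<\theta\}$ and
$$
\Psi(E)=\int_{E(\pi/2)}w(\dist(u,E))\,d\sigma(u),\qquad\Psi(\emptyset)=0.
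$$
Although $w$ changes sign, $\Psi$ is monotone. This will allow us to disregard distant centres.

\begin{lemma}
\label{monotone}
If $E_0\subset E$, then $\Psi(E_0)\leq\Psi(E)$.
\end{lemma}
\proof We may assume that $E=E_0\cup\{e\}$. Let $\Delta(\theta)=\sigma(E(\theta)\setminus E_0(\theta))$. We claim that
\begin{equation}
\label{Delta}
\Delta(\theta)\geq2s(\theta)\,\Delta({\textstyle\frac\pi2})\mbox{ \ \ for }0<\theta\leq{\textstyle\frac\pi2}.
\end{equation}
Put $m^2=2s(\theta)=1-\cos\theta$ with $0<m\leq1$. Move each point $u$ at distance $\alpha\in(0,\frac\pi2)$ from $e$ along the arc towards $e$, to the point $u'$ at distance $\alpha'$ where
$1-\cos\alpha'=m^2(1-\cos\alpha)$. Then $\alpha'<\theta$, and the map is injective and multiplies measure by $m^2$. We have $u'=pu+qe$ with $p,q\geq0$, where
$$
p=\frac{\sin\alpha'}{\sin\alpha}=m\,\frac{\cos(\alpha'/2)}{\cos(\alpha/2)}\geq m^2,\qquad
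q=\cos\alpha'-p\cos\alpha\leq1-m^2=\cos\theta.
$$
If $u\notin E_0(\frac\pi2)$, then $\langle u',e'\rangle\leq q\leq\cos\theta$ for all $e'\in E_0$, so $u'\notin E_0(\theta)$. This proves (\ref{Delta}). Since
$$
\Psi(E)=w({\textstyle\frac\pi2})\,\sigma(E({\textstyle\frac\pi2}))+\int_{\pi/4}^{\pi/2}(-w'(\theta))\,\sigma(E(\theta))\,d\theta,
$$
and (\ref{Delta}) is an equality at $\frac\pi2$, we get $\Psi(E)-\Psi(E_0)\geq2\Delta(\frac\pi2)\Psi(\{e\})$. Finally, (\ref{Jw}) yields $\Psi(\{e\})=(w(0)-a)s(\frac\pi4)>0$.
\proofbox

\section{Marchal cells and the inequalities of Hales}
\label{secmarchal}

We follow \cite[Chapter~6]{Hal12}; the cells were introduced by C. Marchal \cite{Mar11}. Let $Z\subset\R^3$ be a packing set. We call $\xi$ a {\it pole} of a small set $S\subset Z$ if $\|\xi-x\|=\sqrt2$ for all $x\in S$, and $\|\xi-y\|\geq\sqrt2$ for all $y\in Z$. We need three types of cells.
\begin{description}
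\item{$\bullet$} A {\it 4-cell} is the convex hull of a small quadruple $S$.
\item{$\bullet$} A {\it 3-cell} is the convex hull of a small triple $S$ and one of its poles.
\item{$\bullet$} The {\it 2-cell} of a small pair $S$ is the union of the triangles $[S\cup\{\xi\}]$ over all poles $\xi$ of $S$.
\end{description}
In \cite{Hal12}, the last set is cut further into wedges. This makes no difference, as the quantity $\gamma$ below is additive over the wedges. The vertices of a cell are the points of $S$, its edges are the pairs in $S$, and $h(\varepsilon)$ is half the length of an edge $\varepsilon$.

Let $L(h)=\max\{0,(1.26-h)/0.26\}$, let $\omega_*=3\arccos\frac13-\pi$, and let
$$
\mu=\frac{4\sqrt2\,(6\omega_*-\pi)}{3(4\pi-20\omega_*)}=0.20331\ldots,\qquad
\Lambda=\lambda+12\mu=8.0966\ldots.
$$
In the notation of \cite{Hal12}, $\mu=8m_2$ and $\Lambda=8m_1$. For a cell $X$, we sum over its vertices $x$ and edges $\varepsilon$ to define
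$$
\gamma(X)=V(X)-\Lambda\sum_x{\rm sol}(X,x)+2\mu\sum_\varepsilon{\rm dih}(X,\varepsilon)\,L(h(\varepsilon)),
$$
where ${\rm sol}$ and ${\rm dih}$ are the normalized solid and dihedral angles.

An edge is {\it critical} if $h_-\leq h(\varepsilon)\leq1.3254$, where $h_-=1.2317\ldots$. Let $N(X)$ be the number of critical edges of $X$. Hales attaches a correction $\beta(\varepsilon,X)$ to each critical edge of $X$. It depends only on the edge lengths of $X$, it vanishes unless $X$ is a 4-cell, and its sum over the critical edges of $X$ is zero. A packing set is {\it saturated} if every point of $\R^3$ is at distance less than $2$ from it.

The next theorem collects the cell inequality and the cell cluster inequality of \cite[Section~6.4]{Hal12}, and the local annulus inequality proved in \cite[Chapter~8]{Hal12}. All three are parts of the formally verified proof \cite{Hal17}.

\begin{theo}[Hales]
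\label{hales}
Let $Z\subset\R^3$ be a saturated packing set.
\begin{description}
\item{(i)} If a cell $X$ has no critical edge, then $\gamma(X)\geq0$.
\item{(ii)} If $\varepsilon$ is a critical edge, then
$\sum_X\left(\gamma(X)/N(X)+\beta(\varepsilon,X)\right)\geq0$, where $X$ runs through the cells with edge $\varepsilon$.
\item{(iii)} If $x\in Z$, then $\sum_{y\in Z\setminus\{x\}}L(\|y-x\|/2)\leq12$.
\end{description}
\end{theo}

Statement (iii) passes to every packing set, since $L\geq0$ and every packing set extends to a saturated one. For (i) and (ii), we need an extension that leaves the relevant cells unchanged.

\begin{lemma}
\label{saturate}
For any small pair $\varepsilon$ in a finite packing set $C$, there is a saturated packing set $Z\supset\varepsilon$ having the same cells with edge $\varepsilon$ as $C$.
\end{lemma}
\proof Let $\varepsilon=\{x,-x\}$ and $r=\sqrt{2-\|x\|^2}\leq1$. For a packing set $Z\supset\varepsilon$, let
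$$
F(Z)=\{z\in x^\bot:\ \|z-x\|=\dist(z,Z)\leq\sqrt2\}.
$$
This is a compact convex subset of $rB^3$, and it contains $o$ by Lemma~\ref{small}. Let $W$ be the open $\sqrt2$-neighbourhood of $F(C)$, so $\varepsilon\subset W\subset(r+\sqrt2)B^3$. Add points of $\partial W$ to $C\cap W$ as long as the result is a packing set, and call the final set $Y$.

Suppose that some $p\in W$ has distance at least $2$ from $Y$. Then $\|p\pm x\|\geq2$ gives $\|p\|^2\geq2+r^2$. Hence every $y\in Y$ satisfies
$$
2\langle p,p-y\rangle=\|p\|^2+\|p-y\|^2-\|y\|^2\geq6+r^2-(r+\sqrt2)^2>0.
$$
So $\|tp-y\|$ increases for $t\geq1$, and the point $tp\in\partial W$ could be added to $Y$, a contradiction. Therefore any saturated extension $Z$ of $Y$ satisfies $Z\cap W=C\cap W$.

It follows that $F(C)\subset F(Z)$. Suppose that $z\in F(Z)\setminus F(C)$, and let $z'$ be the last point of $[o,z]$ in $F(C)$. Then $\|z'-x\|<\sqrt2$, and some $y\in C$ is strictly closer than $x$ to points of $[z',z]$ arbitrarily near $z'$. This $y$ lies in $W$, hence in $Z$, contradicting $[o,z]\subset F(Z)$. Thus $F(Z)=F(C)$.

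The circumcentres and poles of the small sets containing $\varepsilon$ lie in this common set, and so the small sets themselves lie in $W$. Hence $C$ and $Z$ have the same small sets containing $\varepsilon$, with the same poles.
\proofbox

\begin{coro}
\label{global}
For a finite packing set, the sum of $\gamma(X)$ over all 4-cells, all 3-cells, and the 2-cells with $h(\varepsilon)\geq1.2$ is non-negative.
\end{coro}
\proof By Lemma~\ref{saturate}, Theorem~\ref{hales} (i) and (ii) hold for finite packing sets. Adding (ii) over all critical edges shows that the cells having a critical edge contribute a non-negative total. All these cells occur in our sum, and (i) applies to the remaining terms.
\proofbox

\section{Dirichlet--Voronoi cells and the local inequality}
\label{seclocal}

We fix a finite packing set $C$, and set $P=[C]$ and $K=P+\varrho_0B^3$. To study a point $x\in C$, we translate it to $o$. Its Dirichlet--Voronoi cell is
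$$
D(x)=\{z:\ \langle z,y\rangle\leq\|y\|^2/2\mbox{ for all }y\in C\setminus\{o\}\}.
$$
Let $E$ be the set of directions of the points of $C\setminus\{o\}$, and let $\nu(x)=1-\sigma(E(\frac\pi2))$. This is the measure of the normal cone of $P$ at $x$, therefore
\begin{equation}
\label{nu}
\sum_{x\in C}\nu(x)=1.
\end{equation}

We call $y\in C\setminus\{o\}$ a {\it neighbour} if $h=\|y\|/2<\sqrt2$. Let $E_0$ be the set of directions of the neighbours, and let $D_0\supset D(x)$ be the polyhedron defined by the inequalities of the neighbours alone. The two polyhedra agree inside $\sqrt2B^3$. By Lemma~\ref{small}, each neighbour $y$ gives a facet of $D_0$ with $y/2$ in its relative interior.

A {\it spoke} is a maximal segment or half-line in such a facet that starts at $y/2$. Let $t\in(h,\infty]$ be the norm of its endpoint, and let $\Theta=\arccos(h/t)$ be the angle it subtends at $o$. The spoke is {\it short} if $t<\sqrt2$, and {\it long} otherwise. We write $\theta_h=\arccos(h/\sqrt2)\leq\frac\pi4$.

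Let $\tau$ be the measure on spokes that is uniform in their direction and has mass $1$ on each facet. The radial projections of the spokes cover $E_0(\frac\pi2)$ simply, up to a null set, and there
\begin{equation}
\label{polar}
d\sigma=ds(\theta)\,d\tau,\qquad0\leq\theta\leq\Theta,
\end{equation}
where $\theta$ is the angle from $y$.

By Lemma~\ref{small}, a short spoke ends on an edge of $D_0$ that belongs to a small triple $\{o,y,y'\}$. The circumcentre $q$ of the triple cuts the part of this edge in $\sqrt2B^3$ into two segments $[q,z]$. Here $z$ is either the circumcentre of a small quadruple or a pole of the triple. Thus the triangles spanned by $o$ and the short spokes fill the orthoschemes $[o,y/2,q,z]$. We say that such an orthoscheme is of type 4 or type 3, according to the two kinds of $z$.

Since the circumcentres are relative interior points, every 4-cell is dissected into 24 orthoschemes of type 4, and every 3-cell into 6 orthoschemes of type 3. Similarly, the parts of the long spokes in $\sqrt2B^3$ span with $o$ the halves of the 2-cells. We define
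$$
G(h,\theta)=\frac\pi3h^3\tan^2\theta-\Lambda s(\theta)+\mu L(h),
$$
$$
g(x)=\int_{\rm short}G(h,\Theta)\,d\tau+\int_{{\rm long},\ h\geq1.2}G(h,\theta_h)\,d\tau.
$$
Then $\sum_xg(x)$ is exactly the sum in Corollary~\ref{global}, each edge being counted at both of its endpoints. Hence
\begin{equation}
\label{gsum}
\sum_{x\in C}g(x)\geq0.
\end{equation}
Sections~\ref{secest}--\ref{secbd} are devoted to the following local inequality.

\begin{prop}
\label{local}
Every $x\in C$ satisfies
$$
V(D(x)\cap K)\geq\lambda(1-\nu(x))+\kappa\varrho_0^3\,\nu(x)+g(x).
$$
\end{prop}

\section{Estimates for short and long spokes}
\label{secest}

Let $r$ be the radial function of $D(x)\cap K$, so that $V(D(x)\cap K)=\kappa\int r^3d\sigma$. Let $U\subset E_0(\frac\pi4)$ be the set of directions in which $\partial D(x)$ is closer to $o$ than $\sqrt2$. In terms of (\ref{polar}), it is given by $\theta<\min\{\Theta,\theta_h\}$.

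Consider the circular cone of height $h$ and slant height $\sqrt2$, and let $v(h)$ be the volume of its part within distance $\varrho_0$ of the axis; namely,
$$
v(h)=\left\{
\begin{array}{ll}
\pi\varrho_0^2h\left(1-k/\sqrt{2-h^2}\right)&\mbox{if }2-h^2\geq\varrho_0^2,\\[0.5ex]
\frac\pi3h(2-h^2)&\mbox{if }2-h^2\leq\varrho_0^2.
\end{array}\right.
$$
We set $b(h)=v(h)-\Lambda s(\theta_h)+\mu L(h)$ for $1\leq h<1.2$, and $b(h)=0$ for $h\geq1.2$.

\begin{lemma}
\label{inner}
We have
\begin{equation}
\label{star}
\int_U(\kappa r^3-\Lambda)\,d\sigma+\mu\int L(h)\,d\tau\geq g(x)+\int_{\rm long}b(h)\,d\tau.
\end{equation}
Moreover, if $1\leq h<\sqrt2$, then $b(h)\geq0$ and
\begin{equation}
\label{Ah}
A(h):=b(h)+\mu\left(12s(\theta_h)-L(h)\right)\geq a\,s(\theta_h).
\end{equation}
\end{lemma}
\proof The 4-cells lie in $P$. A small triple has circumradius at least $2/\sqrt3$, so its poles are within $\sqrt{2/3}<\varrho_0$ of its circumcentre, and the 3-cells lie in $K$. Thus a short spoke contributes $\frac\pi3h^3\tan^2\Theta\,d\tau$ to $\kappa\int_Ur^3d\sigma$. A long spoke contributes at least $v(h)\,d\tau$, because $[o,y]\subset P$. As $v(h)=\frac\pi3h^3\tan^2\theta_h$ for $h\geq1.2$, we obtain (\ref{star}).

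Both formulas for $v$ are concave in $h$, and they have the same derivative at the junction. The functions $s(\theta_h)=\frac12(1-h/\sqrt2)$ and $L(h)$ are linear on $[1,1.2]$. So on this interval it suffices to check the two concave functions
$$
v(h)-\Lambda s(\theta_h)+\mu L(h)\mbox{ \ \ and \ \ }v(h)-(\lambda+a)s(\theta_h)
$$
at the endpoints. At $h=1$, the first is $0.056\ldots$ and the second is $0$. At $h=1.2$, both are positive, since $v(1.2)>0.70$ and $s(\theta_{1.2})<0.076$. For $h\geq1.2$, we have $L(h)\leq4s(\theta_h)$, and hence $A(h)\geq8\mu\,s(\theta_h)\geq a\,s(\theta_h)$.
\proofbox

Let $\omega$ be the sum of the solid angles of the 4-cells at $x$. The next lemma is a weighted simplex bound, which limits the loss on the short spokes. Its proof uses the monotonicity of the density in an orthoscheme, as in \cite{Bor78,BBGK}.

\begin{lemma}
\label{shortspokes}
$\displaystyle\int_{\rm short}\left(12s(\Theta)-L(h)\right)d\tau\geq-1.8\,\omega$.
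\end{lemma}
\proof Consider one orthoscheme $[o,y/2,q,z]$. If the points $x_i$ lie on a sphere of radius $R$, and $w_i\geq0$ have sum $1$, then $R^2\geq\sum_{i<j}w_iw_j\|x_i-x_j\|^2$. We use weights proportional to $1$ at $o$ and $y$, and to $2-h^2$ at the other points. This gives $\|q\|^2\geq\frac4{4-h^2}$, and $\|z\|^2\geq\frac{4-h^2}{3-h^2}$ for type 4. For type 3, $\|z\|^2=2$. Setting $p_0^2=(2-h^2)^2/(4-h^2)$, we deduce
\begin{equation}
\label{legs}
\|q-y/2\|\geq p_0\mbox{ \ \ and \ \ }\|z-y/2\|\geq p_0/\cos\psi_*,
\end{equation}
where $\cos^2\psi_*=\frac23$ for type 4, and $\cos^2\psi_*=\frac13$ for type 3.

The orthoscheme projects onto a spherical right triangle. Let $\psi$ be its angle at the direction of $y$, let $\alpha$ be the adjacent leg, and let $\zeta$ be the hypotenuse. The area of the triangle is $\psi-\varphi$, where
$$
\varphi=\arcsin(\cos\alpha\sin\psi)=\arctan(\cos\zeta\tan\psi).
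$$
For fixed $\alpha$, the first expression is concave in $\psi$, and for fixed $\zeta$, the second is convex in $\psi$. Both vanish at $0$. We compare with the triangle corresponding to equality in (\ref{legs}), using the first expression if $\psi\geq\psi_*$, and the second if $\psi\leq\psi_*$. In both cases,
$$
\frac\varphi\psi\leq\frac{\arcsin(c\sin\psi_*)}{\psi_*}
\mbox{ \ \ where \ \ }c=c(h)=\frac h2\sqrt{4-h^2}\in\left[\frac{\sqrt3}2,1\right].
$$
The right-hand side is convex in $c$, and equals $1$ at $c=1$. At $c=\frac{\sqrt3}2$, it equals $\pi/(6\psi_*)$ for type 4, and $\pi/(4\psi_*)$ for type 3. Comparison with the chord gives $1-\varphi/\psi\geq m(1-c)$, with $m=1.114$ and $m=1.327$, respectively.

Next, $c(h)$ is concave. Its tangent at $h=1.08$ has value less than $0.8694$ at $h=1$, and less than $1$ at $h=1.26$. Hence $L(h)\leq7.66\,(1-c(h))$.

The spokes of our orthoscheme have mass $\psi/(2\pi)$, and over them $\int s(\Theta)\,d\tau=(\psi-\varphi)/(4\pi)$. Consequently, over these spokes,
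$$
\int L(h)\,d\tau\leq\frac{15.32}m\int s(\Theta)\,d\tau.
$$
The factor is less than $12$ for type 3, and less than $13.8$ for type 4. The solid angles at $o$ of the orthoschemes of type 4 add up to $\omega$, so the lemma follows.
\proofbox

We now show that if the cell reaches far from its centre, then the long spokes make up for this loss.

\begin{lemma}
\label{longspokes}
If $D_0$ contains a point of norm $T=20/3$, then
$$
\int_{\rm long}J(\Theta)\,d\tau\geq1.8\,\mu\,\omega.
$$
\end{lemma}
\proof We may assume that $\omega>0$. Let $Tu_0\in D_0$ with $u_0\in S^2$. For $t\in[\sqrt2,T]$, let $\Omega_t\subset S^2$ be the union of the spherical polygons of outer unit normals at those vertices of $D_0$ whose norm is less than $t$. The normal cone at the circumcentre of a 4-cell is the cone spanned by that cell, so $\sigma(\Omega_{\sqrt2})=\omega$. Every $u\in\Omega_t$ satisfies $\langle u,Tu_0\rangle<t$. Therefore
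$$
\omega\leq\sigma(\Omega_t)\leq\frac12\left(1+\frac tT\right),\qquad
\omega\leq\omega_0:=\frac12\left(1+\frac{\sqrt2}T\right)<0.6061.
$$
By the isoperimetric inequality on $S^2$, the perimeter of $\Omega_t$ is at least $2\pi f(\sigma(\Omega_t))$, where $f(\xi)=2\sqrt{\xi(1-\xi)}$. Concavity of $f$ gives $f(\omega)\geq\frac\omega{\omega_0}\sqrt{1-2/T^2}$, and then
\begin{equation}
\label{perimeter}
\frac{{\rm per}\,\Omega_t}{2\pi}\geq\min\left\{f(\omega),\sqrt{1-\frac{t^2}{T^2}}\right\}\geq\frac\omega{\omega_0}\sqrt{1-\frac{t^2}{T^2}}.
\end{equation}

Assume that $t$ is not the norm of a vertex. The boundary of $\Omega_t$ is covered by the normal arcs of those edges of $D_0$ that start inside $tB^3$ and leave it. Take such an edge. Let $z$ be its point of norm $t$, and let $q$ be the point of its line closest to $o$. The edge lies in two facets, with neighbours $y$ and $y'$. If $\alpha$ and $\alpha'$ are the angles that $q$ makes with $y$ and $y'$, then the normal arc has length at most $\alpha+\alpha'$.

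In the facet of $y$, we have $p=\|q-y/2\|=h\tan\alpha$ and $\ell=\|z-q\|\leq\sqrt{t^2-h^2}$. The spoke ending at $z$ has polar angle $\psi=\arctan(\ell/p)$. As $z$ moves along the edge,
$$
\frac{d\psi}{dt}=\frac{p\,t}{\ell\,(t^2-h^2)}\geq\frac{\alpha\,h\,t}{(t^2-h^2)^{3/2}}=\frac\alpha t\cdot\frac{\cos\Theta}{\sin^3\Theta}.
$$
The same holds in the facet of $y'$. Thus each of the two facets contributes at least $\frac\alpha{2\pi}H(\Theta)\frac{dt}t$ to our integral, with its own $\alpha$ and $\Theta$, where
$$
H(\theta)=J(\theta)\,\frac{\cos\theta}{\sin^3\theta}
\mbox{ \ \ and \ \ }\Theta\leq\vartheta(t):=\arccos\frac1t.
$$

On $(0,\frac\pi4]$, the function $H(\theta)=\frac a2\cot\theta/(1+\cos\theta)$ is decreasing. On $[\frac\pi4,\frac\pi2)$, in the variable $\chi=1/\sin\theta$,
$$
H=\frac\lambda2\,\chi(\chi-1)(\chi+1)(1-k\chi).
$$
This is log-concave in $\chi$, with value $0.4162\ldots$ at $\chi=\frac54$, and $0.4216\ldots$ at $\chi=\sqrt2$. So for $\theta_1=\arcsin\frac45=\vartheta(\frac53)$, the function $H$ is at least $H(\theta_1)$ on $(0,\theta_1]$, and decreases on $[\theta_1,\frac\pi2)$. In particular,
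$$
H(\Theta)\geq H_0(t):=H(\max\{\vartheta(t),\theta_1\}).
$$
Different pairs of an edge and a facet give different spokes, and $J\geq0$. Hence (\ref{perimeter}) yields
\begin{equation}
\label{longintegral}
\int_{\rm long}J(\Theta)\,d\tau\geq\frac\omega{\omega_0}\int_{\sqrt2}^T\sqrt{1-\frac{t^2}{T^2}}\;H_0(t)\,\frac{dt}t.
\end{equation}

For $t\leq\frac53$, $H_0$ is constant. For $t\geq\frac53$, the substitution $\chi=t/\sqrt{t^2-1}$ turns $H_0(t)\,dt/t$ into $\frac\lambda2(1-k\chi)\,|d\chi|$. We get the following lower bounds.
$$
\begin{array}{|c|c|c|c|}
\hline
\mbox{range of }t&\mbox{range of }\chi&\int H_0\,dt/t&\sqrt{1-t^2/T^2}\\
\hline\hline
[\sqrt2,\,5/3]&\mbox{--}&0.0683&0.968\\
\hline
[5/3,\,13/5]&[13/12,\,5/4]&0.1235&0.920\\
\hline
[13/5,\,25/7]&[25/24,\,13/12]&0.0386&0.844\\
\hline
[25/7,\,41/9]&[41/40,\,25/24]&0.0163&0.730\\
\hline
\end{array}
$$
Thus the integral on the right of (\ref{longintegral}) exceeds $0.224$, while $1.8\,\mu\,\omega_0<0.222$.
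\proofbox

\section{The case of a centre deep in the convex hull}
\label{secdeep}

We prove Proposition~\ref{local} when $0.3\,B^3\subset P$, where $x=o$ as before. In this case $\nu(x)=0$, and $K$ contains the ball of radius $\varrho_0+0.3<\sqrt2$. So outside $U$, we have
$$
\kappa r^3\geq\kappa(\varrho_0+0.3)^3>8.15>\Lambda.
$$
By Theorem~\ref{hales} (iii), $\int L(h)\,d\tau\leq12$. Since $\lambda=\Lambda-12\mu$, Lemma~\ref{inner} gives
$$
V(D(x)\cap K)-\lambda\geq\int_U(\kappa r^3-\Lambda)\,d\sigma+\mu\int L(h)\,d\tau\geq g(x).
$$
\proofbox

\section{The case of a centre near the boundary}
\label{secbd}

We prove Proposition~\ref{local} when $0.3\,B^3\not\subset P$. There is then a $u_0\in S^2$ such that $\langle y,u_0\rangle\leq0.3$ for all $y\in C$. As $\|y\|^2/2\geq2$ for $y\neq o$, we have $\frac{20}3u_0\in D_0$, and Lemma~\ref{longspokes} applies. Outside $E(\frac\pi2)$, we have $r\geq\varrho_0$. So it is sufficient to show that
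$$
\Phi:=\int_{E(\pi/2)}(\kappa r^3-\lambda)\,d\sigma\geq g(x).
$$

\noindent{\bf Step 1 } {\it Discarding the centres that are not neighbours}

Let $u\in E(\frac\pi2)\setminus U$, and let $\theta=\dist(u,E)$ be attained at the direction of $y\in C$. The point $\varrho_0u/\sin\max\{\theta,\frac\pi4\}$ has norm less than $\sqrt2$, so it lies in $D(x)$. It is within distance $\varrho_0$ of the segment $[o,y]$, so it lies in $K$. Hence $\kappa r(u)^3-\lambda\geq w(\dist(u,E))$.

On $U$, both $w(\dist(u,E))$ and $w(\dist(u,E_0))$ equal $w(0)$. Therefore Lemma~\ref{monotone} implies
\begin{eqnarray}
\nonumber
\Phi&\geq&\int_U(\kappa r^3-\lambda-w(0))\,d\sigma+\Psi(E)\\
\nonumber
&\geq&\int_U(\kappa r^3-\lambda-w(0))\,d\sigma+\Psi(E_0)\\
\label{step1}
&=&\int_U(\kappa r^3-\lambda)\,d\sigma+\int_{E_0(\pi/2)\setminus U}w(\dist(u,E_0))\,d\sigma.
\end{eqnarray}

\noindent{\bf Step 2 } {\it Comparing the short and the long spokes}

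Since $\Lambda-\lambda=12\mu$, (\ref{star}) can be rewritten as
$$
\int_U(\kappa r^3-\lambda)\,d\sigma\geq g(x)+\mu\int_{\rm short}(12s(\Theta)-L(h))\,d\tau+\int_{\rm long}A(h)\,d\tau.
$$
In the coordinates (\ref{polar}), we have $\dist(u,E_0)\leq\theta$, and $w$ is non-increasing. Thus the last integral in (\ref{step1}) is at least $\int_{\rm long}\int_{\theta_h}^\Theta w\,ds\,d\tau$. For every long spoke, (\ref{Ah}), the inequality $w(0)>a$ and (\ref{Jw}) give
$$
A(h)+\int_{\theta_h}^\Theta w\,ds\geq J(\Theta).
$$
We conclude from Lemmas~\ref{shortspokes} and \ref{longspokes} that
$$
\Phi-g(x)\geq\mu\int_{\rm short}(12s(\Theta)-L(h))\,d\tau+\int_{\rm long}J(\Theta)\,d\tau\geq0.
$$
\proofbox

\section{The proofs of Theorem~\ref{main} and its corollaries}
\label{secend}

\noindent{\bf Proof of Theorem~\ref{main} } We add Proposition~\ref{local} over $x\in C$, and use (\ref{nu}) and (\ref{gsum}) to obtain
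\begin{equation}
\label{atrho0}
V(P+\varrho_0B^3)\geq\lambda(n-1)+\kappa\varrho_0^3.
\end{equation}
By the Steiner formula, $V(P+\varrho B^3)=V(P)+S\varrho+M\varrho^2+\kappa\varrho^3$ with $S,M\geq0$. Here $S$ is the surface area of $P$, both sides being counted if $P$ is a polygon. So (\ref{atrho0}) reads $V(P)+S\varrho_0+M\varrho_0^2\geq2\pi\varrho_0^2(n-1)$, and the case $\varrho\geq\varrho_0$ follows at once.

For $\varrho<\varrho_0$, eliminating $M$ gives the stability estimate
$$
V(P+\varrho B^3)-2\pi\varrho^2(n-1)-\kappa\varrho^3\geq
\left(1-\frac{\varrho^2}{\varrho_0^2}\right)V(P)+\varrho\left(1-\frac\varrho{\varrho_0}\right)S.
$$
If the left-hand side vanishes, then $S=0$. In that case $P$ is a segment of length $2(n-1)$, and $C$ is a sausage. Conversely, a sausage has $V(P+\varrho B^3)=2\pi\varrho^2(n-1)+\kappa\varrho^3$.
\proofbox

\noindent{\bf Proof of Corollary~\ref{parameters} } Theorem~\ref{main} bounds $\delta_\varrho(B^3)$ from above by the larger of $\kappa/(2\pi\varrho^2)=2/(3\varrho^2)$ and $\kappa/\lambda=\pi/\sqrt{18}$. These are the limit densities of long sausages and of large round pieces of the face-centred cubic packing. They are equal exactly at $\varrho=\varrho_0$.
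\proofbox

\noindent{\bf Proof of Corollary~\ref{container} } We have to show that $V(P+B^3)>\lambda n$ for $n\geq4$. By the isoperimetric inequality, $K$ has surface area at least $(36\pi V(K)^2)^{1/3}$. Since $\lambda-\kappa\varrho_0^3<2.08$, (\ref{atrho0}) yields, for $\varrho\geq\varrho_0$,
\begin{equation}
\label{growth}
V(P+\varrho B^3)>\lambda n-2.08+(\varrho-\varrho_0)\left(36\pi V(K)^2\right)^{1/3}.
\end{equation}
If $n\geq5$, then $V(K)>26.2$ by (\ref{atrho0}), and for $\varrho=1$ the last term exceeds $0.051\cdot42.6>2.08$. If $n=4$, then the sausage is optimal for $\varrho=1$ according to K. B\"or\"oczky, Jr. \cite{Bor93}, and hence $V(P+B^3)\geq22\pi/3>4\lambda$.
\proofbox

Finally, $V(K)\geq\lambda(n-1)$ and $(36\pi\lambda^2)^{1/3}>15$. Thus (\ref{growth}) also shows that $\delta_\varrho(B^3,n)<\pi/\sqrt{18}$ whenever $n\geq2$ and $\varrho\geq\varrho_0+0.14\,(n-1)^{-2/3}$, as claimed in the Introduction.

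\end{document}
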